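\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{enumitem}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\lend}{\mathord{\vdash}}
\newcommand{\rend}{\mathord{\dashv}}
\newcommand{\bl}{\square}
\newcommand{\qs}{\mathsf{s}}
\newcommand{\qr}{\mathsf{r}}
\newcommand{\ql}{\mathsf{l}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{Linear lacunary hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20F69, 20F06, 20F10, 20H20.}

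\begin{document}

\begin{abstract}
We construct finitely generated subgroups of $\SL_d(\Z)$ that are lacunary hyperbolic but not hyperbolic, which answers a question of Olshanskii, Osin and Sapir. They are infinitely presented small cancellation groups, they all lie in a single hyperbolic group, and the gaps between the lengths of their relators can exceed any given computable function.

The same construction shows that no algorithm decides whether two integer matrices generate a free group. It also produces free subgroups of hyperbolic groups with unsolvable membership problem, and free subgroups of hyperbolic groups with distortion $\exp\circ f$ for every superadditive time function $f$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lacunary hyperbolic groups}

An asymptotic cone of a group endowed with a word metric $d$ is an ultralimit of rescaled metrics $d/s_n$, where $s_n\to\infty$. Hyperbolic groups are those for which every such limit is a real tree. Olshanskii, Osin and Sapir \cite{OOS} called a finitely generated group \textit{lacunary hyperbolic} when at least one of these limits is a real tree. The basic non-hyperbolic examples, which go back to Thomas and Velickovic \cite{TV}, are given by infinite small cancellation presentations in which each relator is much longer than the previous one. More generally, imposing relations at widely separated scales yields lacunary hyperbolic groups with many unusual properties, see \cite{OOS} and, for a recent instance, \cite{EZ}.

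In several natural classes of groups, however, one asymptotic cone is enough to detect hyperbolicity. Kapovich and Kleiner proved this for finitely presented groups \cite[Theorem 8.1]{OOS}. Le Boudec, who developed the theory for locally compact groups, proved it for connected Lie groups and for compactly generated linear algebraic groups over ultrametric local fields of characteristic zero. For those groups a cut-point in one asymptotic cone already forces hyperbolicity \cite[Theorem 1.5]{LB}. He also showed that finitely generated solvable subgroups of a finitely generated lacunary hyperbolic group are virtually cyclic \cite[Corollary 6.7]{LB}.

\subsection{Linear groups and subgroups of hyperbolic groups}

These results leave aside finitely generated matrix groups, for which Olshanskii, Osin and Sapir asked the following question, recorded as Problem 4.4 in \cite{Sap}.

\begin{center}
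\textit{Is every linear lacunary hyperbolic group hyperbolic?}
\end{center}

The usual constructions are of little help here. They rely on the freedom to choose a new relator at each step, whereas finitely many matrices determine all their relations at once. Our main result shows that the answer is nevertheless negative, even over $\Z$, and even among subgroups of hyperbolic groups.

\begin{thm}\label{thm-intro-main}
There exist an integer $d$ and a torsion-free hyperbolic group $H\leq \SL_d(\Z)$ with the following property. For every computable function $f:\N\to\N$, some subgroup of $H$ has an infinite $C'(1/10)$ presentation
\[ \langle x_1,x_2,x_3,x_4 \mid r_1,r_2,r_3,\ldots\rangle \]
in which $|r_{j+1}|>f(|r_j|)$ for every $j\geq 1$.
\end{thm}

Some restriction on $f$ is needed, since $H$ has only countably many finitely generated subgroups. We actually prove a more precise statement (see Theorem \ref{thm-presentation}): on a logarithmic scale, the relators can be made to appear exactly at the times when a given Turing machine emits a signal.

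\begin{cor}\label{cor-intro}
The group $H$, and hence $\SL_d(\Z)$, contains infinitely many pairwise non-quasi-isometric $4$-generated subgroups that are lacunary hyperbolic and not finitely presented. In particular these subgroups are not hyperbolic.
\end{cor}

Each of these subgroups has an asymptotic cone that is a real tree, and by \cite[5.F]{Gro} another one that is not simply connected. Cornulier and Le Boudec \cite{CLB} proved that a finitely generated metabelian or nilpotent-by-cyclic group is either finitely presented or \textit{densely related}, meaning that it has new relations at every scale. A lacunary hyperbolic group is never densely related \cite{CLB}, so this alternative fails for linear groups and for subgroups of hyperbolic groups.

\subsection{The freeness problem}

Klarner, Birget and Satterfield \cite{KBS} proved that one cannot decide whether finitely many integer matrices generate a free semigroup. To our knowledge the corresponding problem for groups has remained open; we refer to \cite{DF} for a survey of algorithmic problems about linear groups. Many properties of subgroups of hyperbolic groups are known to be undecidable \cite{BMS} thanks to the construction of Rips \cite{Rips}, but the subgroups used there contain an infinite finitely generated normal subgroup, and this does not give access to freeness.

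\begin{thm}\label{thm-intro-free}
Let $H$ and $d$ be as in the proof of Theorem \ref{thm-intro-main}.
\begin{enumerate}[label=(\alph*)]
\item No algorithm decides whether four given elements of $H$ generate a free group. This remains true under the promise that, on these generators, the subgroup has a $C'(1/10)$ presentation with at most one relator.
\item No algorithm decides whether two given matrices of $\SL_{3d}(\Z)$ generate a free group.
\end{enumerate}
The same holds if one asks instead whether the given elements are a basis of a free group.
\end{thm}

In particular, given generators of a hyperbolic subgroup of $H$, one cannot compute a finite presentation on these generators. Bridson and Wilton \cite{BW} obtained results of this kind for finitely presentable subgroups of direct products of hyperbolic groups, and of groups of integer matrices.

\subsection{Distortion of free subgroups}

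If $G\leq H$ are finitely generated groups, the distortion of $G$ in $H$ is the function
\[ \Dist_G^H(n)=\max\{|g|_G \,:\, g\in G,\ |g|_H\leq n\}. \]
We write $f\simeq g$ if there is an integer $C$ such that $f(n)\leq Cg(Cn)$ and $g(n)\leq Cf(Cn)$ for all $n\geq1$. The study of distortion was promoted by Gromov \cite[Chapter 3]{Gro}, and Olshanskii and Sapir realized a very large class of functions inside a product of two free groups \cite{OS}. For free subgroups of hyperbolic groups, the known examples include iterated exponentials \cite{Mit}, distortion at least as large as any given Ackermann function \cite{BDR}, and iterated exponentials of $n^{p/q}$ for rational $p/q>1$ \cite{DR}. Rips' construction gives subgroups with unsolvable membership problem, but these are not finitely presented.

Call $f:\N_{\geq1}\to[1,\infty)$ a \textit{time function} if some deterministic one-tape Turing machine, started on the binary expansion of $n$, halts after a number of steps that is within a bounded factor of $f(n)$. Counting down from $N$ in binary takes a number of steps comparable to $N$, so it is enough that one can compute $f(n)$ up to a bounded factor in time $O(f(n))$. Recall that $f$ is superadditive if $f(n+n')\geq f(n)+f(n')$.

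\begin{thm}\label{thm-intro-dist}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There is a torsion-free hyperbolic group with a free subgroup of rank $4$ whose membership problem is unsolvable. In particular the distortion of this subgroup has no computable upper bound.
\item For every superadditive time function $f$, there is a torsion-free hyperbolic group $H$ with a free subgroup $G$ of rank $4$ such that $\Dist_G^H\simeq \exp\circ f$.
\end{enumerate}
\end{thm}

For example $\exp(n\log n)$, $\exp(n^{\sqrt2})$ and $\exp(n^{\pi})$ all occur.

\subsection{Structure of the paper}

Section \ref{sec-preli} gathers what we need about small cancellation groups and Turing machines. Linearity will come from the work of Wise, Haglund--Wise and Agol, which is the only deep result that we use.

In Section \ref{sec-group} we attach a finitely presented small cancellation group to a rewriting system. Rewriting rules become relators as in Post's work \cite{Post}, and they are padded with long words as in Rips' construction. The difference with \cite{Rips} is that tape letters conjugate the padding subgroups into themselves in one direction only. We then compute exact presentations of certain subgroups, provided that the part of a configuration on either side of the head determines the part on the other side. The injectivity argument runs Dehn's algorithm inside a folded graph, in the manner of Arzhantseva--Olshanskii \cite{AO} and of Wise's maps with no missing shells \cite{Wise21}.

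In Section \ref{sec-simul} we show that any Turing machine can be simulated under this constraint, by writing the history of the computation at both ends of the tape. Section \ref{sec-lac} contains the proofs of Theorem \ref{thm-intro-main}, Corollary \ref{cor-intro} and Theorem \ref{thm-intro-free}, and Section \ref{sec-dist} contains the proof of Theorem \ref{thm-intro-dist}. Recording the history, and undoing a computation as we do in Section \ref{sec-dist}, are ideas borrowed from Bennett's work on reversible computation \cite{Ben}.

\section{Preliminaries}\label{sec-preli}

If $Y$ is an alphabet, then $Y^*$ is the set of positive words in $Y$, and $Y^+$ is the set of non-empty ones. We write $|w|$ for the length of a word $w$, and $w^{\rev}$ for the word $w$ read backwards.

\subsection{Small cancellation groups}

All presentations in this paragraph have finitely many generators, and non-empty cyclically reduced relators. A \textit{piece} is a word that occurs at two different places in the cyclic words $R^{\pm1}$, where $R$ ranges over the relators. The presentation is $C'(\mu)$ if every piece occurring in a relator $R$ has length less than $\mu|R|$. We always take $\mu\leq 1/6$, and our convention excludes relators that are proper powers.

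Greendlinger's lemma \cite[Theorem V.4.4]{LS} asserts that a non-empty freely reduced word representing the identity contains a subword of some cyclic word $R^{\pm1}$ of length greater than $(1-3\mu)|R|$. It implies that no relator follows from the others, so that an infinite $C'(1/6)$ presentation never defines a finitely presentable group.

We will use the following three known results.

\begin{thm}[\cite{Wise04,Agol,HW}]\label{thm-linear}
A group with a finite $C'(1/6)$ presentation is torsion-free and hyperbolic, and embeds in $\SL_d(\Z)$ for some $d$.
\end{thm}

Here the first two properties are classical. Such a group acts geometrically on a CAT(0) cube complex by \cite{Wise04}, so it is virtually special by \cite{Agol}, and therefore linear over $\Z$ by \cite{HW}.

\begin{prop}[{\cite[Proposition 3.12]{OOS}}]\label{prop-oos}
Let $G$ be given by an infinite $C'(1/10)$ presentation, and let $\ell_1<\ell_2<\cdots$ be the lengths of the relators. Then $G$ is lacunary hyperbolic if and only if the sequence $(\ell_{j+1}/\ell_j)$ is unbounded.
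\end{prop}

\begin{prop}[\cite{Bow}, see also \cite{CLB}]\label{prop-bow}
If two infinite $C'(1/10)$ presentations define quasi-isometric groups, then there is a constant $C$ such that the length of any relator of one of them is within a factor $C$ of the length of some relator of the other.
\end{prop}

Given a $C'(1/100)$ presentation, we say that a word is \textit{tight} if it is freely reduced and contains no subword of a cyclic word $R^{\pm1}$ of length greater than $0.97|R|$. A non-empty tight word is non-trivial in the group by Greendlinger's lemma. The next lemma is a form of Strebel's description of bigons \cite{Str}, and is only needed for the upper bound in Theorem \ref{thm-intro-dist}(b).

\begin{lem}\label{lem-tight}
Let $H$ be given by a finite $C'(1/100)$ presentation whose relators have length at most $M\geq 1$. If a tight word $w$ represents $g\in H$, then $|w|\leq M|g|_H$.
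\end{lem}

\begin{proof}
Let $v$ be a geodesic word for $g$, which is tight as well, and take a reduced van Kampen diagram for $wv^{-1}$. The two boundary paths are simple, because no non-empty subword of $w$ or $v$ is trivial. So the diagram is a chain of segments and discs, and each disc is bounded by a subpath $w'$ of $w$ and a subpath $v'$ of $v$ meeting at two corners. It is enough to show that $|w'|\leq M|v'|$.

By \cite[Theorem 9.4]{MW}, such a disc is a single face, or is a ladder (a row of faces in which only consecutive ones meet), or has at least three shells. A shell is a face bounded by one outer arc and at most three pieces. Its outer arc is longer than $0.97$ times its perimeter, so it has a corner in its interior. Hence the disc is a single face, or a ladder with one corner in each end face. The boundary of every face then consists of at most two pieces, one arc of $w'$ and one arc of $v'$. The last arc contains an edge since $w$ is tight. So there are at most $|v'|$ faces, and the inequality follows.
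\end{proof}

\subsection{Turing machines}

A \textit{Turing machine} consists of a finite alphabet $A$ containing a blank symbol $\bl$, a finite set $P$ of states, a finite set $\Delta$ of rules of the form
\[ \delta:\quad \eta\, p\, \xi\longrightarrow v\,p'\,v' \qquad (\eta,\xi\in A,\ \ p,p'\in P,\ \ v,v'\in A^*,\ \ |v|+|v'|=2), \]
and a subset of $\Delta$ whose elements are called \textit{marked}. It is \textit{deterministic} if distinct rules have distinct left-hand sides. A \textit{tape word} is an element of $A^+PA^+$. The rule $\delta$ applies to the tape words $T=T'\eta p\xi T''$, and we set
\[ T\cdot\delta=\bl\,T'vp'v'T''\,\bl. \]
This is the usual one-tape model, in which we add a blank at both ends after every step. A \textit{computation} from $T$ is a word $h=\delta_1\cdots\delta_k\in\Delta^*$ such that $T\cdot h=(\cdots(T\cdot\delta_1)\cdots)\cdot\delta_k$ is defined. Note that $|T\cdot h|=|T|+2|h|$.

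If the machine is deterministic, there is at most one computation from $T$ of each length. In this case we denote by $I(T)$ the set of integers $k\geq1$ such that the computation of length $k$ exists and ends with a marked rule.

\section{Hyperbolic groups associated to rewriting systems}\label{sec-group}

\subsection{Rewriting systems}

In this paper a \textit{rewriting system} consists of disjoint finite sets $Y$ of letters and $Q$ of states, and a finite set $\Theta$ of \textit{instructions}
\[ \theta:\quad \alpha\, q\,\beta\longrightarrow\alpha' q'\beta' \qquad (q,q'\in Q,\ \ \alpha,\beta,\alpha',\beta'\in Y^*), \]
some of which are \textit{marked}. A \textit{configuration} is a word $\sigma q\tau$, with \textit{left part} $\sigma\in Y^*$, state $q\in Q$ and \textit{right part} $\tau\in Y^*$. The \textit{configuration graph} has the configurations as vertices, and for each triple $e=(\sigma,\theta,\tau)\in Y^*\times\Theta\times Y^*$ it has an oriented edge
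\[ e:\quad \sigma\alpha\, q\,\beta\tau\longrightarrow\sigma\alpha' q'\beta'\tau. \]
Its components are those of the underlying unoriented graph.

A union $\Gamma$ of components is called \textit{separated} if any two distinct configurations of $\Gamma$ with the same state have distinct left parts and distinct right parts.

For the rest of this section we fix a rewriting system, and an integer $m\geq3$ bounding the lengths of both sides of all the instructions.

\subsection{Construction of the group}

Let $F$ be the free group with basis $a,b$.

\begin{lem}\label{lem-code}
There exist an integer $\nu\geq2$ and positive words
\[ \varphi_y(x)\quad (y\in Y,\ x\in\{a,b\}),\qquad u_\theta\quad(\theta\in\Theta), \]
called code words, such that with $K=100(2\nu+m)$ we have:
\begin{enumerate}[label=(\roman*)]
\item every code word is a product of copies of $a^2$ and $b^2$;
\item $|\varphi_y(x)|=K$, and $|u_\theta|$ is $K^5$ if $\theta$ is marked and $2K$ otherwise;
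\item no word of length $\nu$ occurs at two different places in the list of code words.
\end{enumerate}
\end{lem}

\begin{proof}
Take a de Bruijn word, that is, a positive word in $a,b$ of length $2^n$ in which no word of length $n$ occurs twice. Replace each letter by its square, and put $\nu=2n+2$. The original word has no run of $n+1$ equal letters, so a subword of length $\nu$ of the new word contains both $a$ and $b$. This locates the division into squares, hence determines $n$ consecutive letters of the original word, and hence the position of the subword. For large $n$ we have $2^{n+1}\geq 2|Y|K+|\Theta|K^5$, and we cut off consecutive subwords of the required lengths, which are all even.
\end{proof}

We view $\varphi_y$ as an endomorphism of $F$, and for $\sigma=y_1\cdots y_n\in Y^*$ we put $\varphi_\sigma=\varphi_{y_1}\circ\cdots\circ\varphi_{y_n}$. This map multiplies the length of positive words by $K^{|\sigma|}$. Let $\bar a,\bar b$ and $\bar y$ $(y\in Y)$ be new letters. We denote by $\bar w$ the barred copy of a word $w$, and by $\bar F$ the free group with basis $\bar a,\bar b$.

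The \textit{group of the rewriting system} is the group $H$ with generating set $\{a,b,\bar a,\bar b\}\sqcup Y\sqcup\bar Y\sqcup Q$ and relations
\begin{align}
y\,x\,y^{-1}&=\varphi_y(x) && (y\in Y,\ x\in\{a,b\}),\label{rel-left}\\
\bar y^{-1}\bar x\,\bar y&=\overline{\varphi_y(x)} && (y\in Y,\ x\in\{a,b\}),\label{rel-right}\\
\alpha\, q\,\bar\beta&=u_\theta\;\alpha' q'\bar\beta'\;\bar u_\theta && (\theta:\alpha q\beta\to\alpha'q'\beta' \text{ in }\Theta).\label{rel-instr}
\end{align}
If $c=\sigma q\tau$ is a configuration, we write $[c]$ for the element $\sigma q\bar\tau$ of $H$.

\begin{prop}\label{prop-sc}
This presentation is $C'(1/100)$. In particular $H$ is torsion-free and hyperbolic, and embeds in some $\SL_d(\Z)$.
\end{prop}

\begin{proof}
Each relator is cyclically reduced. As a cyclic word, it consists of one or two \textit{long parts}, which are code words up to bars and inversion, separated by \textit{short parts} of length at most $m$. So any subword of length $2\nu+m$ contains $\nu$ consecutive letters of a long part. Each code word is used once without bars and once with bars, and the only other letters from $\{a,b,\bar a,\bar b\}$ are isolated between two letters from $Y^{\pm1}\cup\bar Y^{\pm1}$. By Lemma \ref{lem-code}(iii), these $\nu$ letters therefore occur at only one place. Hence pieces have length less than $2\nu+m=K/100$, while relators have length greater than $K$. The last assertion is Theorem \ref{thm-linear}.
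\end{proof}

\subsection{Subgroups associated to separated components}

To an edge $e=(\sigma,\theta,\tau)$ of the configuration graph we associate the positive words
\[ \lambda(e)=\varphi_\sigma(u_\theta)\in F,\qquad \rho(e)=\overline{\varphi_{\tau^{\rev}}(u_\theta)}\in\bar F. \]
If $e$ goes from $c$ to $c'$, then the defining relations give $[c]=\lambda(e)[c']\rho(e)$. The following theorem says that on a separated union of components there are no other relations.

\begin{thm}\label{thm-embed}
Let $\Gamma$ be a separated union of components, and let $c_0$ be a vertex of $\Gamma$. Let $\Pi$ be the group generated by $a,b,\bar a,\bar b$ and by one letter $t_c$ for each vertex $c$ of $\Gamma$, subject to
\[ t_{c_0}=1,\qquad t_c=\lambda(e)\,t_{c'}\,\rho(e)\quad\text{for every edge $e:c\to c'$ of $\Gamma$}. \]
Then the assignment
\[ x\mapsto x,\qquad \bar x\mapsto[c_0]\,\bar x\,[c_0]^{-1}\quad(x\in\{a,b\}),\qquad t_c\mapsto[c][c_0]^{-1} \]
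defines an injective homomorphism $\Pi\to H$.
\end{thm}

We will realize $\Pi$ as the fundamental group of a $2$-complex $Z=Z(\Gamma)$, whose edges are labelled by generators of $H$. The vertex set of $Z$ is the disjoint union $Y^*\sqcup\bar Y^*$, and the base point $o$ is the empty word of $Y^*$. The edges are the following:
\begin{itemize}
\item loops labelled $a$ and $b$ at each $\sigma\in Y^*$, and loops labelled $\bar a$ and $\bar b$ at each $\bar\tau\in\bar Y^*$;
\item for each $y\in Y$, an edge labelled $y$ from $\sigma$ to $\sigma y$, and an edge labelled $\bar y$ from $\bar y\bar\tau$ to $\bar\tau$;
\item for each configuration $\sigma q\tau$ of $\Gamma$, a \textit{state edge} labelled $q$ from $\sigma$ to $\bar\tau$.
\end{itemize}
Every relation \eqref{rel-left} can be read along a closed path at every vertex $\sigma$, and every relation \eqref{rel-right} at every vertex $\bar\tau$. If $(\sigma,\theta,\tau)$ is an edge of $\Gamma$, then both sides of the relation \eqref{rel-instr} for $\theta$ label paths from $\sigma$ to $\bar\tau$. We attach a $2$-cell along each of the resulting closed paths. Reading labels defines a homomorphism $\pi_1(Z,o)\to H$.

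Since $\Gamma$ is separated, the $1$-skeleton of $Z$ is \textit{folded}: two distinct edges with the same label have distinct origins and distinct endpoints. Consequently a path is determined by its label and by its position at any one time, and a path without backtracking has a freely reduced label.

\begin{lem}\label{lem-rep}
Every element of $\pi_1(Z,o)$ is represented by a closed path with tight label.
\end{lem}

\begin{proof}
Take a shortest representative, whose label is freely reduced. Suppose that it has a subpath $\gamma$ labelled by a subword of a cyclic word $R^{\pm1}$ of length greater than $0.97|R|$. We will find a $2$-cell labelled by $R$ whose boundary shares an edge with $\gamma$, at the same position in $R$. As $Z$ is folded, $\gamma$ then runs along the boundary of this cell. Replacing $\gamma$ by the rest of the boundary gives a shorter representative, which is a contradiction.

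If $R$ comes from \eqref{rel-left}, then $\gamma$ reads some letter of the long part. The corresponding edge is a loop at a vertex $\sigma\in Y^*$, and the cell labelled by $R$ at $\sigma$ is as required. The case of \eqref{rel-right} is the same.

Assume that $R$ comes from the relation \eqref{rel-instr} for $\theta$. The arc of $R$ that $\gamma$ does not read has length less than $0.03(2|u_\theta|+2m)<|u_\theta|$, so it cannot meet both short parts. Hence, up to orientation, $\gamma$ has a subpath reading the whole of one short part. Suppose that this part is $\alpha q\bar\beta$, and consider the configuration of $\Gamma$ given by its state edge. A path labelled $\alpha$ arrives at the origin of this edge, so the left part ends with $\alpha$. Similarly the right part begins with $\beta$. So the configuration has the form $\sigma\alpha q\beta\tau$. Since $\Gamma$ is a union of components, it contains the edge $(\sigma,\theta,\tau)$, and the associated cell is as required. If the short part is $\alpha'q'\bar\beta'$, the same argument shows that the configuration is the endpoint of an edge $(\sigma,\theta,\tau)$, and we conclude in the same way.
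\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-embed}]
The homomorphism $\pi_1(Z,o)\to H$ is injective by Lemma \ref{lem-rep}, because non-empty tight words are non-trivial in $H$. It remains to compute $\pi_1(Z,o)$.

The edges with labels in $Y\cup\bar Y$, together with the state edge of $c_0$, form a maximal tree. So $\pi_1(Z,o)$ has generators $x_\sigma$ and $\bar x_\tau$ given by the loops, and generators $t_c$ given by the state edges, with $t_{c_0}=1$. Their images in $H$ are $\sigma x\sigma^{-1}$, $[c_0]\bar\tau^{-1}\bar x\bar\tau[c_0]^{-1}$ and $[c][c_0]^{-1}$. The cells of the first two kinds express $x_{\sigma y}$ as the word $\varphi_y(x)$ in $a_\sigma,b_\sigma$, and $\bar x_{y\tau}$ as the word $\varphi_y(x)$ in $\bar a_\tau,\bar b_\tau$. By induction on length, they eliminate all the loop generators except those of the empty words, which we call $a,b,\bar a,\bar b$, and they give
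\begin{equation}\label{eq-loops}
x_\sigma=\varphi_\sigma(x),\qquad \bar x_\tau=\overline{\varphi_{\tau^{\rev}}(x)}.
\end{equation}
The cell of an edge $e:c\to c'$ then gives the relation $t_c=\lambda(e)t_{c'}\rho(e)$. Hence $\pi_1(Z,o)=\Pi$.
\end{proof}

\section{A separated simulation of Turing machines}\label{sec-simul}

The configurations of a Turing machine are far from being separated in general, as one half of the tape says little about the other. In this section we simulate a Turing machine $(A,P,\Delta)$, not necessarily deterministic, by a head that sweeps the whole tape at every step and records the rule it has used at both ends.

Let $Y=A\sqcup P\sqcup\Delta\sqcup\{\lend,\rend\}$, and let $Q$ consist of a state $\qs$ and of two states $\qr_\delta,\ql_\delta$ for each $\delta\in\Delta$. The instructions, none of which is marked, are:
\begin{align}
\qs\,\xi&\longrightarrow\xi\,\qs && (\xi\in A),\tag{I1}\\
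\eta\,\qs\,p\,\xi&\longrightarrow v\,p'\,\qr_\delta\,v' && (\delta:\eta p\xi\to vp'v'\text{ in }\Delta),\tag{I2}\\
\qr_\delta\,\xi&\longrightarrow\xi\,\qr_\delta && (\xi\in A,\ \delta\in\Delta),\tag{I3}\\
\qr_\delta\,\rend&\longrightarrow\bl\,\ql_\delta\,\rend\,\delta && (\delta\in\Delta),\tag{I4}\\
y\,\ql_\delta&\longrightarrow\ql_\delta\,y && (y\in A\cup P,\ \delta\in\Delta),\tag{I5}\\
\lend\,\ql_\delta&\longrightarrow\delta\,\lend\,\qs\,\bl && (\delta\in\Delta).\tag{I6}
\end{align}

Fix a tape word $T$. We let $\Lambda(T)$ be the subgraph of the configuration graph spanned by the configurations of the following three types:
\begin{enumerate}[label=(\roman*)]
\item $h\,\lend\,W_1\,\qs\,W_2\,\rend\,h^{\rev}$, where $W_1W_2=T\cdot h$ and $W_1\in A^*$;
\item $h\,\lend\,W_1\,\qr_\delta\,W_2\,\rend\,h^{\rev}$, where $\bl W_1W_2\bl=T\cdot h\delta$ and $W_2\in A^*$;
\item $h\,\lend\,W_1\,\ql_\delta\,W_2\,\rend\,\delta\,h^{\rev}$, where $\bl W_1W_2=T\cdot h\delta$.
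\end{enumerate}
Here $h$ in type (i), and $h\delta$ in types (ii) and (iii), range over the computations from $T$. We call $h$ the \textit{history} of the configuration. We write $B(h)$ for the configuration of type (i) with $W_1$ empty, and $E(h\delta)$ for the configuration of type (ii) with $W_2$ empty. Finally $c_T=\lend\,\qs\,T\,\rend$ is the configuration $B(h)$ with $h$ empty.

\begin{prop}\label{prop-tree}
The graph $\Lambda(T)$ is a separated component of the configuration graph. It is a tree whose edges are oriented away from $c_T$, and it is a finite or infinite directed path if the machine is deterministic.
\end{prop}

\begin{proof}
We list all the edges of the configuration graph at a vertex of each type.

\textit{Type} (i). If $W_2$ begins with a letter of $A$, the only outgoing edge is given by (I1). Otherwise $W_2$ begins with a letter of $P$, and there is one outgoing edge (I2) for each rule $\delta$ applying to $T\cdot h$. It leads to type (ii). If $W_1$ is non-empty, the only incoming edge is given by (I1). If $W_1$ is empty and $h=h'\delta$, the only incoming edge is given by (I6), and comes from type (iii) with history $h'$. The vertex $c_T$ has no incoming edge.

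\textit{Type} (ii). The only outgoing edge is given by (I3) if $W_2$ is non-empty. Otherwise it is given by (I4), and leads to type (iii). The word $W_1$ contains a letter of $P$, so it is non-empty. If it ends with a letter of $A$, the only incoming edge is given by (I3). If it ends with the letter of $P$, the only incoming edge is given by the instruction (I2) for $\delta$, and comes from type (i).

\textit{Type} (iii). The only outgoing edge is given by (I5) if $W_1$ is non-empty. Otherwise it is given by (I6), and leads to $B(h\delta)$. The only incoming edge is given by (I5) if $W_2$ is non-empty. Otherwise it is given by (I4), and comes from $E(h\delta)$.

All these edges have both ends in $\Lambda(T)$. Every vertex is reached from $c_T$ by a directed path, and every vertex other than $c_T$ has exactly one incoming edge. So $\Lambda(T)$ is a component and is a tree, which branches only where several rules apply.

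Suppose finally that we know the state of a vertex, and either its left part or its right part. The state gives the type, as well as $\delta$ in types (ii) and (iii). The known part gives $h$ and one of the words $W_1,W_2$. Since $h$ and $\delta$ determine $W_1W_2$, we know the whole configuration. Hence $\Lambda(T)$ is separated.
\end{proof}

We will use rewriting systems obtained by adding instructions to (I1)--(I6). Given such a system and its code words, define the \textit{weight} of a path in the configuration graph as the sum of $|\lambda(e)|+|\rho(e)|$ over its edges.

\begin{lem}\label{lem-weight}
A directed path in $\Lambda(T)$ whose vertices have histories of length less than $k$ has weight at most $48K^{3k+|T|+1}$.
\end{lem}

\begin{proof}
An edge whose origin is $\sigma q\tau$ has weight at most $2K(K^{|\sigma|}+K^{|\tau|})$. If the history has length $j-1$, then $|\sigma|$ and $|\tau|$ are at most $3j+|T|$. The vertices of the path with a given $j$ and a given type differ only by the position of the head, so their left parts have distinct lengths, and so have their right parts. Their total contribution is thus at most $2K\cdot4K^{3j+|T|}$. Summing over the three types and over $j\leq k$ gives the result.
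\end{proof}

\section{Lacunary hyperbolic subgroups of hyperbolic groups}\label{sec-lac}

\subsection{Overlaps between blocks}

We keep the notation of Section \ref{sec-group}. A \textit{block} is a word of the form $\varphi_\sigma(u_\theta)$. Note that its length is at least $2K^{|\sigma|+1}$.

\begin{lem}\label{lem-overlap}
Let $\sigma,\sigma'\in Y^*$ and $\theta,\theta'\in\Theta$, and put $n=\min(|\sigma|,|\sigma'|)$. Assume that a word $w$ with $|w|\geq2K^{n+1}-3$ occurs in $\varphi_\sigma(u_\theta)$ after $i$ letters, and in $\varphi_{\sigma'}(u_{\theta'})$ after $i'$ letters. Then $(\sigma,\theta,i)=(\sigma',\theta',i')$.
\end{lem}

\begin{proof}
We argue by induction on $n$, noting that $|w|\geq K\geq3\nu$. If $n=0$ we may assume that $\sigma$ is empty, so that $w$ occurs in $u_\theta$. If $\sigma'$ were non-empty, then $\varphi_{\sigma'}(u_{\theta'})$ would be a product of code words $\varphi_y(x)$, and one of them would contain $\nu$ consecutive letters of $w$. This is excluded by Lemma \ref{lem-code}(iii). So $\sigma'$ is empty, and the same property gives $\theta=\theta'$ and $i=i'$.

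If $n\geq1$, write $\sigma=y\sigma_1$ and $\sigma'=y'\sigma_1'$. The two blocks are $\varphi_y(v)$ and $\varphi_{y'}(v')$, where $v=\varphi_{\sigma_1}(u_\theta)$ and $v'=\varphi_{\sigma'_1}(u_{\theta'})$, so they are divided into code words of length $K$. Each of the two divisions cuts the first $3\nu$ letters of $w$ at most once. Hence some $\nu$ consecutive letters are cut by neither, and Lemma \ref{lem-code}(iii) gives $y=y'$ and $i\equiv i' \pmod K$. The two divisions therefore agree on $w$.

Since $\varphi_y(a)\neq\varphi_y(b)$, the complete code words inside $w$ spell $\varphi_y(w_1)$ for a word $w_1$ that occurs in $v$ after $\lceil i/K\rceil$ letters and in $v'$ after $\lceil i'/K\rceil$ letters. We have $|w_1|\geq|w|/K-2\geq2K^n-3$. By induction $\sigma_1=\sigma_1'$, $\theta=\theta'$ and $\lceil i/K\rceil=\lceil i'/K\rceil$, and the congruence gives $i=i'$.
\end{proof}

\subsection{Subgroups with prescribed relator lengths}

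\begin{thm}\label{thm-presentation}
For every deterministic Turing machine, there exist a group $H$ with a finite $C'(1/100)$ presentation, an integer $K\geq100$, and an algorithm that associates four elements of $H$ to each tape word $T$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The subgroup $G_T$ generated by these elements has a $C'(1/10)$ presentation on them, with exactly one relator $R_k$ for each $k\in I(T)$, and
\[ K^{3k+|T|+3}\leq|R_k|\leq2K^{3k+|T|+3}. \]
\item The group $G_T$ is free if and only if $I(T)$ is empty.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the rewriting system made of (I1)--(I6) and, for each marked rule $\delta$, the marked instruction
\[ \theta_\delta:\quad\qr_\delta\,\rend\longrightarrow\qr_\delta\,\rend. \]
Let $H$ be its group, and let $K$ be given by Lemma \ref{lem-code}. The four elements associated to $T$ are $a$, $b$, $[c_T]\bar a[c_T]^{-1}$ and $[c_T]\bar b[c_T]^{-1}$.

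\medskip
\textit{The presentation.} By Proposition \ref{prop-tree}, the component of $c_T$ is separated. It consists of the directed path $\Lambda(T)$, with one loop $e_k$ for each $k\in I(T)$. If $h\delta$ is the computation of length $k$ and $T\cdot h\delta=\bl W\bl$, then this loop is based at $E(h\delta)$, and
\[ e_k=(\sigma_k,\theta_\delta,h^{\rev}),\qquad \sigma_k=h\,\lend\,W,\qquad |\sigma_k|=3k+|T|-2. \]
Writing $\lambda_k=\lambda(e_k)$ and $\rho_k=\rho(e_k)$, we obtain
\begin{equation}\label{eq-marked}
|\lambda_k|=K^{3k+|T|+3},\qquad|\rho_k|=K^{k+4}.
\end{equation}

We apply Theorem \ref{thm-embed} with $c_0=c_T$. The relations coming from the edges of $\Lambda(T)$ eliminate all the generators $t_c$. In particular they give $1=U_k\,t_{E(h\delta)}\,V_k$, where $U_k$ is the product of the words $\lambda(e)$ along the path from $c_T$ to $E(h\delta)$, and $V_k$ is the product of the words $\rho(e)$ in the opposite order. The relation of the loop $e_k$ then becomes
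\[ U_k\lambda_kU_k^{-1}\cdot V_k^{-1}\rho_kV_k=1. \]
Let $R_k$ be the freely reduced form of the left-hand side. It is cyclically reduced, being the product of a non-trivial element of $F$ and a non-trivial element of $\bar F$. We have shown that
\[ G_T=\langle a,b,\bar a,\bar b\mid R_k\ (k\in I(T))\rangle. \]

\medskip
\textit{Lengths.} Lemma \ref{lem-weight} and \eqref{eq-marked} give
\begin{equation}\label{eq-small}
2|U_k|+2|V_k|+|\rho_k|\leq97K^{3k+|T|+1}\leq|\lambda_k|/100.
\end{equation}
The words $U_k$ and $\lambda_k$ are positive, so reducing $U_k\lambda_kU_k^{-1}$ just deletes the longest common suffix of $U_k\lambda_k$ and $U_k$. Thus, as a reduced word,
\[ R_k=U_k\,\lambda_k'\,N_k^{-1}\,S_k, \]
where $\lambda_k'$ is a prefix of $\lambda_k$ of length at least $|\lambda_k|-|U_k|$, the word $N_k$ is a prefix of $U_k$, and $S_k$ is a non-empty word in barred letters. By \eqref{eq-small}, at most $|\lambda_k|/100$ letters of $R_k$ lie outside $\lambda_k'$. In particular $|\lambda_k|\leq|R_k|\leq2|\lambda_k|$.

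\medskip
\textit{Small cancellation.} Let $w$ be a subword of the cyclic word $R_k$ with $|w|\geq|R_k|/10$. We must show that $w$ is not a piece. It meets $\lambda_k'$ in at most two intervals, of total length at least $0.09|\lambda_k|$. So one of these intervals, say $w_1$, satisfies
\[ |w_1|\geq|\lambda_k|/25\geq4K^{|\sigma_k|+1}. \]
Consider any occurrence of $w$ in a cyclic word $R_j^{\pm1}$. Since $w_1$ is a positive word in $a,b$, it lies inside $U_j\lambda'_j$ if the sign is positive, and inside $N_j$ otherwise. Both words are prefixes of $U_j\lambda_j$, which is a product of blocks. Either $w_1$ contains one of these blocks entirely, or it lies in the union of two consecutive ones, and then at least half of $w_1$ lies in one of them.

In both cases Lemma \ref{lem-overlap} applies to this block and to $\lambda_k$. It shows that the block comes from the same word $\sigma_k$ and the same marked instruction as $\lambda_k$, and that the positions agree. The blocks of $U_j$ come from unmarked instructions, so the block is $\lambda_j$ and the sign is positive. Now $\sigma_j=\sigma_k$ forces $j=k$, and the occurrence of $w$ is the original one. This proves (a).

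\medskip
\textit{Freeness.} If $I(T)$ is empty then $G_T$ is free by (a). Conversely, all the exponent sums of the relators are even by Lemma \ref{lem-code}(i), so $G_T$ maps onto $(\Z/2\Z)^4$. If $G_T$ is free, it must therefore have rank $4$. Free groups of finite rank are Hopfian, so the four generators form a basis, and $I(T)$ is empty.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec-main}

Let $(\chi_i)_{i\in\N}$ be a standard enumeration of the partial computable functions. We fix a deterministic Turing machine and a computable sequence of tape words $(T_i)$ with the following behaviour. Started on $T_i$, the machine computes $\chi_i(1),\chi_i(2),\ldots$ in turn. Once it has obtained $\chi_i(j)$, it waits for at least $\chi_i(j)$ steps and then applies one marked rule. Marked rules are used at no other time. Thus
\[ I(T_i)=\{k_1(i)<k_2(i)<\cdots\}, \]
where $k_j(i)$ is defined if and only if $\chi_i(1),\ldots,\chi_i(j)$ are defined. Moreover $k_j(i)$ is a partial computable function of $(i,j)$, and $k_j(i)\geq\chi_i(j)$.

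Let $H$ and $K$ be given by Theorem \ref{thm-presentation} for this machine. By Theorem \ref{thm-linear} the group $H$ is torsion-free and hyperbolic, and we fix an embedding $H\leq\SL_d(\Z)$.

\begin{proof}[Proof of Theorem \ref{thm-intro-main}]
By Kleene's recursion theorem, there is an index $i$ such that $\chi_i(1)=0$ and
\[ \chi_i(j+1)=\max\left\{f(n)\,:\,n\leq2K^{3k_j(i)+|T_i|+3}\right\}\qquad(j\geq1). \]
By induction on $j$, all the values $\chi_i(j)$ and $k_j(i)$ are defined. So $G_{T_i}$ has an infinite $C'(1/10)$ presentation with relators $r_j=R_{k_j(i)}$, and
\[ |r_{j+1}|>k_{j+1}(i)\geq\chi_i(j+1)\geq f(|r_j|).\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro}]
The groups just constructed are not finitely presented, and by Proposition \ref{prop-oos} they are lacunary hyperbolic as soon as $f(n)\geq n^2$.

Suppose that finitely many of them have been chosen. Their sequences $(k_j)$ are computable, so there is a computable function $\omega$ such that, for every $n$, each of these groups has a relator whose length lies in $(n^2,\omega(n)]$. Apply the construction to $f(n)=n\,\omega(n)$, and let $\ell_1<\ell_2<\cdots$ be the lengths of the new relators. Any number in $(\ell_j^2,\omega(\ell_j)]$ differs from each of $\ell_1,\ell_2,\ldots$ by a factor greater than $\ell_j$. By Proposition \ref{prop-bow}, the new group is not quasi-isometric to any of the previous ones.
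\end{proof}

\subsection{Application to the freeness problem}

\begin{proof}[Proof of Theorem \ref{thm-intro-free}]
We keep the notation of Section \ref{subsec-main}. From an integer $n$ one can compute an index $i$ such that $\chi_i(1)=\chi_n(n)$ and $\chi_i(2)$ is undefined. Put $T=T_i$. If $\chi_n(n)$ is undefined then $I(T)$ is empty, and the four generators of $G_T$ are a basis of a free group. Otherwise $I(T)$ has one element, and $G_T$ is a one-relator $C'(1/10)$ group that is not free. So (a) follows from the unsolvability of the halting problem.

For (b), let $L$ be a free group of rank $2$, and let $L_0$ be a normal subgroup of index $3$. Then $L_0$ is free of rank $4$. Sending a fixed basis of $L_0$ to the generators of $G_T$ defines a representation $\pi:L_0\to\SL_d(\Z)$. Let $\tilde\pi$ be the induced representation of $L$. It takes values in $\SL_{3d}(\Z)$, because the three summands are permuted cyclically, and the images of a basis of $L$ can be computed from $n$.

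The kernel of $\tilde\pi$ is the intersection of three conjugates of $\ker\pi$, which are normal subgroups of $L_0$. Finitely many non-trivial normal subgroups of a free group have non-trivial intersection, so $\tilde\pi$ is faithful if and only if $\pi$ is. Finally $\tilde\pi(L)$ is not abelian, since $\tilde\pi(L_0)$ maps onto $G_T$ and the commutator of $a$ and $b$ is a tight word. Hence if $\tilde\pi(L)$ is free then it has rank $2$, and $\tilde\pi$ is faithful by the Hopf property. So the two matrices generate a free group if and only if they are a basis of a free group, if and only if $\chi_n(n)$ is undefined.
\end{proof}

\section{Distorted free subgroups of hyperbolic groups}\label{sec-dist}

In Section \ref{sec-lac} a marked rule created a loop in the configuration graph, and hence a relation. Here it will instead lead to a second copy of the computation, along which one can travel backwards. No relation is created, but short configurations become joined by very long paths.

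\subsection{Computations in two phases}

Consider a Turing machine with a partition $\Delta=\Delta_0\sqcup\Delta_1$, and a tape word $T$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item every computation from $T$ belongs to $\Delta_0^*\Delta_1^*$;
\item distinct rules of $\Delta_1$ have distinct left-hand sides;
\item marked rules belong to $\Delta_1$, and no rule applies after a marked rule.
\end{enumerate}
A computation $h_0\in\Delta_0^*$ is \textit{successful} if there is a computation $h_0h_1$, with $h_1\in\Delta_1^*$, that ends with a marked rule. Such an $h_1$ is unique.

We enlarge the rewriting system (I1)--(I6) as follows. We add states $\hat\qs$ and $\hat\qr_\delta,\hat\ql_\delta$ for $\delta\in\Delta_1$. We add copies of (I1), and of (I2)--(I6) for $\delta\in\Delta_1$, in which the states $\qs,\qr_\delta,\ql_\delta$ carry a hat. Finally, for each marked rule $\delta$ we add the marked instruction
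\[ \qr_\delta\,\rend\longrightarrow\hat\qr_\delta\,\rend. \]
We write $\hat c$ for a configuration $c$ with a hat on its state. Let $H$ be the group of this system, which is torsion-free and hyperbolic by Proposition \ref{prop-sc}, and let
\[ G=\langle a,\ b,\ [c_T]\bar a[c_T]^{-1},\ [c_T]\bar b[c_T]^{-1}\rangle\leq H. \]
For a computation $h_0\in\Delta_0^*$ we put $g(h_0)=[\hat B(h_0)][c_T]^{-1}$.

\begin{prop}\label{prop-member}
The group $G$ is free on the four given generators, and $g(h_0)\in G$ if and only if $h_0$ is successful.
\end{prop}

\begin{proof}
Let $\hat\Lambda$ be the hatted copy of the graph obtained from $\Lambda(T)$ by deleting the vertices with state $\qr_\delta$ or $\ql_\delta$, $\delta\in\Delta_0$. Let $\Gamma$ be the union of $\Lambda(T)$, of $\hat\Lambda$, and of the marked edges from $E(h)$ to $\hat E(h)$, where $h$ ranges over the computations ending with a marked rule. By Proposition \ref{prop-tree}, $\Gamma$ is a union of components. It is separated, because $\Lambda(T)$ is separated and the two copies have no state in common.

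By (P1) and (P2), the components of $\hat\Lambda$ are directed paths, one for each computation $h_0\in\Delta_0^*$. The path of $h_0$ starts at $\hat B(h_0)$ and follows the rules of $\Delta_1$ from there. By (P3), it is joined to $\Lambda(T)$ by exactly one edge if $h_0$ is successful, and by none otherwise. So $\Gamma$ is a forest, and $\hat B(h_0)$ lies in the component $\Gamma_0$ of $c_T$ if and only if $h_0$ is successful.

Apply Theorem \ref{thm-embed} to $\Gamma$ and $c_0=c_T$. Since $\Gamma$ is a forest, $\Pi$ is free. A basis consists of $a,b,\bar a,\bar b$, together with $t_c$ for one arbitrarily chosen vertex $c$ in each component other than $\Gamma_0$. Hence $t_c\in\langle a,b,\bar a,\bar b\rangle$ if and only if $c\in\Gamma_0$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro-dist}(a)]
Let the rules of $\Delta_1$ form a deterministic machine with unsolvable halting problem, arranged to end every halting computation with a marked rule. Let the rules of $\Delta_0$, which use new states, write an arbitrary input on a blank tape and then enter the initial state of that machine. Given an input, one can compute a word $h_0$ that writes it, and hence the element $g(h_0)$. By Proposition \ref{prop-member}, this element belongs to $G$ if and only if the machine halts on that input. So the membership problem is unsolvable. Since $H$ has solvable word problem, a computable upper bound for the distortion would solve it, and so there is no such bound.
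\end{proof}

\subsection{Computing the distortion}

\begin{proof}[Proof of Theorem \ref{thm-intro-dist}(b)]
By superadditivity, $f$ is increasing, $f(n)\geq n$, and $Cf(n)\leq f(Cn)$ for every integer $C\geq1$. So it is enough to find an integer $C$ such that for all $n\geq1$,
\[ \Dist_G^H(Cn)\geq\exp(f(n)/C)\qquad\text{and}\qquad\Dist_G^H(n)\leq\exp(Cf(Cn)). \]

Let the rules of $\Delta_1$ form a machine showing that $f$ is a time function, with a final marked rule added. Let the rules of $\Delta_0$, which use new states, increment a binary counter from zero an arbitrary number $n\geq1$ of times, and then start that machine on the result. Call $h_n\in\Delta_0^*$ this computation. Performing $n$ increments takes a number of steps comparable to $n$, so $|h_n|$ is comparable to $n$. The successful computations are exactly the $h_n$, and the length $k(n)$ of the complete computation $h_n'$ extending $h_n$ is comparable to $f(n)$. We keep the notation of the proof of Proposition \ref{prop-member}, and identify $G$ with $F*\bar F$.

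\medskip
\textit{Lower bound.} The element $g(h_n)$ has length $O(n)$ in $H$. In the tree $\Gamma_0$, the geodesic from $c_T$ to $\hat B(h_n)$ follows $\Lambda(T)$ up to $E(h_n')$, crosses a marked edge $e$, and then goes backwards in $\hat\Lambda$. The relations of Theorem \ref{thm-embed} along this geodesic give
\[ g(h_n)=\hat U\,\lambda(e)^{-1}\,U^{-1}\cdot V^{-1}\rho(e)^{-1}\,\hat V, \]
where $U\in F$ and $V\in\bar F$ are the products of the words $\lambda$ and $\rho$ along the first part, and $\hat U\in F$ and $\hat V\in\bar F$ are those along the last part. As in \eqref{eq-marked}, we have $|\lambda(e)|=K^{3k(n)+|T|+3}$. A path in $\hat\Lambda$ has the same weight as its copy in $\Lambda(T)$, so Lemma \ref{lem-weight} gives $|U|+|\hat U|\leq|\lambda(e)|/2$. Projecting onto $F$, we obtain
\[ |g(h_n)|_G\geq|\lambda(e)|/2\geq\exp(k(n)), \]
which proves the first inequality.

\medskip
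\textit{Upper bound.} Let $g\in G$ with $|g|_H\leq n$, and let $Z=Z(\Gamma_0)$, so that $G=\pi_1(Z,o)$. By Lemmas \ref{lem-rep} and \ref{lem-tight}, $g$ is represented by a closed path $\gamma$ in $Z$ of length at most $Mn$, where $M$ depends only on $H$.

Assign to each vertex of $Z$ the number of its letters that belong to $\Delta$ or $\bar\Delta$. This number vanishes at $o$ and changes by at most one along any edge. Indeed, for a configuration with history $h$, it equals $|h|$ on the left part, and $|h|$ or $|h|+1$ on the right part. So the state edges crossed by $\gamma$ come from configurations with histories of length at most $Mn$, and these configurations have length $O(n)$. The other edges change the length of a vertex by at most one, so all the vertices of $\gamma$ are words of length $O(n)$.

The element $g$ is a product of at most $Mn$ of the generators $x_\sigma^{\pm1}$, $\bar x_\tau^{\pm1}$ and $t_c^{\pm1}$, namely those attached to the edges of $\gamma$. By \eqref{eq-loops}, those of the first two kinds have length $K^{O(n)}$ in $G$. The length of $t_c$ in $G$ is at most the weight of the geodesic from $c_T$ to $c$ in $\Gamma_0$. If $c\in\Lambda(T)$, this weight is $K^{O(n)}$ by Lemma \ref{lem-weight}.

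Otherwise $c$ lies on the component of $\hat\Lambda$ that starts at $\hat B(h_j)$ for some $j$. Then $h_j$ is a prefix of the history of $c$, so $j=O(n)$. The geodesic consists of a directed path in $\Lambda(T)$, one marked edge, and a subpath of this component, and all its vertices have histories of length at most $k(j)$. By Lemma \ref{lem-weight} and \eqref{eq-marked}, its weight is $K^{O(k(j))}$. Since $k(j)=O(f(j))$, we conclude that $|g|_G\leq\exp(Cf(Cn))$ for a suitable constant $C$.
\end{proof}

\end{document}
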